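\documentclass[english]{lipics-v2021}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{openproblem}[theorem]{Open Problem}
\newcommand{\key}{\mathrm{key}}
\newcommand{\clock}{\mathrm{clock}}
\title{Undirected single-source shortest paths in $O(m(\log^* n)^4)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\nolinenumbers

\begin{document}
\maketitle

\begin{abstract}
We show that single-source shortest paths in any undirected graph with $n$ vertices, $m$ edges and non-negative real weights can be computed deterministically in $O(m(\log^* n)^4)$ time. The algorithm runs on the real RAM without the floor function, and needs neither separators nor an embedding. For sparse graphs the best previous bound was $O(n\log\log\log n)$. The main ingredient is a decomposition of an arbitrary weighted graph into a core, whose weights can be nearly sorted in almost linear time, and small gadgets, whose orders of magnitude need not be known in advance.
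\end{abstract}

\section{Introduction}

The single-source shortest path (SSSP) problem asks for the distances from one vertex of a weighted graph to all others. For non-negative real weights, Dijkstra's algorithm with Fibonacci heaps takes $O(m+n\log n)$ time~\cite{FT}. The logarithm is the price of sorting the vertices by distance, which the problem does not require.

One line of work avoids this price by restricting the graph. Henzinger, Klein, Rao and Subramanian~\cite{HKRS} obtained linear time in planar graphs, and Tazari and M\"uller-Hannemann~\cite{TM} in minor-closed classes. Gudmundsson, Sha and Wong~\cite{GSW} study Euclidean graph classes with sublinear separators, and ask the following.

\begin{openproblem}\label{op:1}
For which graph classes, beyond the minor-closed ones, can SSSP be solved in linear time?
\end{openproblem}

These results rest on separators, so they say nothing about expanders, or about Euclidean graphs with many long edges. Another line of work restricts the weights instead. Thorup~\cite{Tho} obtained linear time in every undirected graph with integer weights, by reading their binary representations. For real weights no such method is available, and the best bound for undirected graphs is the recent $O(m+n\log\log\log n)$ of Gholami and Hajiaghayi~\cite{GH}. This leaves a quantitative form of Open Problem~\ref{op:1}.

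\begin{openproblem}\label{op:2}
How close to linear time can one get on all undirected graphs with real weights?
\end{openproblem}

\subsection{Our contribution}

We come within a polynomial in the iterated logarithm.

\begin{theorem}\label{thm:sssp}
SSSP in a connected undirected graph with $n$ vertices, $m$ edges and non-negative real weights can be solved deterministically in $O(m(\log^* n)^4)$ time on the real RAM.
\end{theorem}

For sparse graphs this is $o(n\log^{(i)}n)$ for every fixed $i$, where $\log^{(i)}$ is the $i$-times iterated logarithm. So among undirected graphs, separators and geometry can save at most a factor $O((\log^* n)^4)$.

The theorem has two limits. First, the bound is not linear, so Open Problem~\ref{op:1} is not settled, and \cite{GH} remains faster when $m\ge n\log\log\log n$. Second, besides adding, subtracting and comparing weights, we multiply them by constants, including large powers of two. The algorithm of \cite{GH} works in the stricter comparison-addition model, and we do not know whether our bound holds there. We never multiply two weights and never round. Every test is therefore linear in the weights, and sorting still needs $\Omega(n\log n)$ such tests.

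\subsection{Techniques}

An edge of weight $w$ can be relaxed out of order by a constant fraction of $w$. Bucket-based algorithms exploit this, but they must know the order of magnitude of each weight, which takes a binary search per edge. We avoid most of these searches in three steps.

First, we split the graph into a \emph{core} and \emph{gadgets} of polylogarithmic size. In the core, magnitudes can be inferred from a few sampled edges. A gadget is separated in magnitude from all of its neighbours, and we do not search for its magnitude.

Second, we run a bucket algorithm on the core alone and evaluate gadgets lazily. A tentative distance inside a gadget is passed, with its exact offset, to the nearest core vertex. This gives the correct wake-up time without a bucket. Other routes through a gadget need a timer at the gadget's own magnitude. We get it by offering an upper bound to the core vertex at the far end of the route. Either that vertex will be reached much sooner anyway, and no timer is needed, or it now sits in a bucket of the right magnitude.

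Third, each gadget is a recursive instance of the same online problem. An operation passes to at most one gadget, and the distances to the core are computed only once. The costs of the $O(\log^* n)$ levels of recursion therefore add up and do not multiply.

\subsection{Related work}

Pettie and Ramachandran~\cite{PR} adapted Thorup's algorithm to real weights. Their bound is $O(m\alpha(m,n)+\min\{n\log n,n\log\log r\})$, where $r$ is the ratio of the extreme weights. They also showed that the second term is unavoidable for hierarchy-based algorithms. Duan, Mao, Shu and Yin~\cite{DMSY} broke the sorting barrier for undirected graphs in randomized $O(m\sqrt{\log n\log\log n})$ time; see also~\cite{KR}. For directed graphs, see~\cite{DMMSY,DMSY26}.

We borrow several ideas. Relaxing out of order is due to Dinitz~\cite{Din}. Buckets over a hierarchy of tree clusters, with split-findmin for the keys, come from~\cite{Tho,PR}. Attaching vertices to their nearest centre appears in~\cite{DMSY}, and the edges between Voronoi cells were used by Mehlhorn~\cite{Meh}. Our rounds with iterated-logarithm parameters follow Fredman and Tarjan~\cite{FT}, and our choice of windows is the shifting technique~\cite{HM}.

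\subsection{Paper organization}

Section~\ref{sec:prelim} defines the online problem. Section~\ref{sec:main} solves it, given a decomposition that meets four criteria. Section~\ref{sec:decomp} computes such a decomposition for every graph.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. The \emph{bottleneck distance} $\beta(u,v)$ is the least possible weight of the heaviest edge on a path from $u$ to $v$.

\begin{definition}
A connected graph with positive weights is \emph{normal} if each edge has a designated endpoint, its \emph{head}, at which it is a lightest edge, and no vertex is the head of more than two edges. The other endpoint is the \emph{tail}.
\end{definition}

Edges remain undirected. A normal graph with $N$ vertices has at most $2N$ edges, and its connected induced subgraphs are normal.

\begin{fact}\label{fact:tools}
The following hold deterministically.
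\begin{enumerate}[(a)]
\item A minimum spanning tree (MST) of a graph with $O(N)$ edges can be found in $O(N\log^*N)$ time~\cite{FT}.
\item For $O(N)$ given pairs in a tree on $N$ vertices, the lowest common ancestors and the heaviest edges on the connecting paths can be found in $O(N\log^*N)$ time~\cite{Tar}.
\item Let a sequence of $N$ keys be partitioned into intervals. Any $q$ operations that split an interval, decrease a key, or return the interval containing an item and its least key, take $O((N+q)\log^*N)$ time~\cite{Gab,GT}.
\end{enumerate}
\end{fact}

\begin{definition}[online problem]
Some vertices of a normal graph are \emph{sources}, with non-negative labels that are fixed but not known in advance. Let $d(v)$ be the minimum, over all sources, of the label plus the distance to $v$. A \emph{run} is a sequence of the following operations.
\begin{itemize}
\item $\textsc{Offer}(v,\kappa)$ announces a number $\kappa\ge d(v)$.
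\item $\textsc{Query}(x,t,\tau)$, with $\tau>0$, returns either $d(x)$ or ``later''. It may return ``later'' only if $d(x)\ge t-\tau$. The caller makes two promises:
\begin{enumerate}[(Q1)]
\item every source with label less than $t$ has been offered with that label;
\item $d(x)\le t+100\tau$.
\end{enumerate}
\end{itemize}
\end{definition}

The times $t$ of successive queries need not increase.

\section{The main theorem}\label{sec:main}

\begin{theorem}\label{thm:online}
A normal graph $H$ with $N$ vertices can be preprocessed in $O(N(\log^*N)^4)$ time, so that any run of $q$ operations takes $O((q+N\log^*N)(\log^*N)^2)$ time.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
Contract the edges of weight zero. Subdivide every other edge into two equal halves, with the new vertex as the head of both. The result is normal and has $O(m)$ vertices. Let $S$ be its total weight. Offer the source with label $0$ and call $\textsc{Query}(v,2S,S/2)$ for every $v$. Since $d(v)\le S$, no answer is ``later''. A search along tight edges gives a shortest path tree.
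\end{proof}

If $N\le2^{128}$, we answer a query in constant time: run Dijkstra's algorithm from the offers made so far, and return the result if it is less than $t$.

Now let $N>2^{128}$. A \emph{decomposition} adds at most $N$ pendant vertices to $H$, which changes no distance. It partitions the vertices into a \emph{core}, which contains the added vertices, and \emph{gadgets}. Each gadget $g$ has two numbers $0<a(g)\le\Delta(g)$. For a vertex $x$, let $c(x)$ be a nearest core vertex and $h(x)$ its distance. We require these \textbf{criteria}.

\begin{enumerate}[(I)]
\item Every gadget induces a connected subgraph with at most $4\log^2N$ vertices.
\item Each edge leaving a gadget $g$ is \emph{heavy} or \emph{light} for $g$, and at least one is light. A heavy edge has weight at least $1000\Delta(g)$. A light edge has weight at least $a(g)$, and its outer endpoint $y$ is called a \emph{port} of $g$. A port lies in the core or in a gadget $g'$ with $1000\Delta(g')\le a(g)$. For each port $y$, any two vertices of $g\cup\{c(y)\}$ are within distance $\Delta(g)$.
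\item Any two ports $y,y'$ of $g$ satisfy $\beta(c(y),c(y'))\le a(g)/100$.
\item We are given a weighted tree $\mathcal T$ on the core, with at most $N$ vertices and the same bottleneck distances as $H$. The ends of a tree edge of weight $w$ are within distance $2w$ in $H$. Each tree edge has a \emph{rounded weight} $\hat w$ with $w\le\hat w<2w$. The edges are sorted by $\hat w$, and the ratio of a larger rounded weight to a smaller one is a power of two or at least $2^{N/2}$.
\end{enumerate}

By (II), $h(x)\le\Delta(g)$ for $x\in g$, and $h(y)\le a(g)/1000$ for each port $y$ of $g$. The next proposition is proved in Section~\ref{sec:decomp}.

\begin{proposition}\label{prop:decomp}
A decomposition satisfying (I)--(IV) can be computed in $O(N(\log^*N)^2)$ time.
\end{proposition}

\subsection{Clusters and bands}

Cut the sorted list of rounded weights into \emph{segments}, wherever the ratio of consecutive weights is at least $2^{N/2}$. For a segment with extreme values $\alpha\le\omega$, the numbers $2^j\alpha$ in $[2^{-11}\alpha,2N\omega]$ are called \emph{scales}. For a scale $\theta$, a \emph{$\theta$-component} is a component of the tree edges with $\hat w\le\theta$. The \emph{length} of a subtree is the sum of its rounded weights.

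At the smallest scale the \emph{clusters} are the single vertices. At each later scale $\theta$, view a $\theta$-component as a rooted tree of clusters of the previous scale, and process it bottom-up. Join each old cluster to the pieces passed up by its children. If the result has length at least $\theta$, it is a $\theta$-cluster. Otherwise pass it up. A piece left over at the root joins an adjacent $\theta$-cluster, or becomes a cluster if there is none.

This step increases the rounded diameter by at most $6\theta$, and the scales at least double. So any two vertices of a $\theta$-cluster are within distance $24\theta$ in $H$. Also, a $\theta$-cluster has length at least $\theta$ or is a whole $\theta$-component.

A $\theta$-cluster is \emph{isolated} if every tree edge leaving it has $\hat w\ge2^{11}\theta$. By (IV), every path from it to another core vertex then has an edge heavier than $1024\theta$.

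We organize the clusters into \emph{bands}, starting with the band of the whole core. Let $X$ be a set of core vertices.
\begin{itemize}
\item If $X$ is a single vertex, its band is \emph{trivial}. It has one cluster, of scale $0$, which is both root and leaf.
\item Otherwise the root is $X$, at the smallest scale at which $X$ is a cluster. The children of a cluster are its subclusters of the previous scale. We stop descending at isolated clusters. These are the \emph{leaves}, and each has a band of its own.
\end{itemize}
At the last scale of a segment and the first scale of the next, every component is one isolated cluster. So within a band, a child has exactly half the scale of its parent.

\begin{lemma}\label{lem:bands}
The bands contain $O(N)$ clusters and can be built in $O(N\log^*N)$ time.
\end{lemma}
\begin{proof}
There are at most $\sum_{e:\hat w(e)\le\theta}\hat w(e)/\theta$ clusters of scale $\theta$ and length at least $\theta$. Over all scales this is at most $2N$. Any other non-isolated cluster is a whole component with a leaving edge of rounded weight in $(\theta,2^{11}\theta)$. Each edge accounts for $O(1)$ of these. A leaf of a non-trivial band is the only child of its parent, and there is one root per such leaf, plus one. For the construction, sweep through the scales with a union-find structure, touching only components that have several clusters or gain an edge.
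\end{proof}

\subsection{The data structure}

\subparagraph{Preprocessing.}
We apply Theorem~\ref{thm:online} recursively to the subgraph induced by each gadget.

Next we compute $h$, one gadget at a time, so that gadgets containing ports of $g$ come before $g$. Such an order exists by (II). A shortest path from the core to a vertex of $g$ uses no edge that is heavy for $g$. So we start a run on $g$, offer $h(y)+w(yu)$ at $u$ for each light edge $yu$, and query every vertex with $t=2\Delta(g)$ and $\tau=\Delta(g)/2$. We then obtain $c$ by following tight edges.

An edge $xy$ with $c(x)\ne c(y)$ is a \emph{cross edge}. It belongs to the lowest band containing $c(x)$ and $c(y)$, in which these lie in different leaves. Its \emph{span} is $\ell=h(x)+w(xy)+h(y)$. If $\theta$ is the scale of either leaf, then
\begin{equation}\label{eq:span}
\ell>1024\,\theta\qquad\text{and}\qquad w(xy)+h(y)\ge\ell/2 .
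\end{equation}
The second inequality holds because $h(x)\le w(xy)+h(y)$.

For a gadget $g$, let $B(g)$ be the lowest band containing $c(y)$ for all ports $y$. Let $z_g$ be one of these vertices $c(y)$.

\subparagraph{State.}
A run on $H$ begins a fresh run on every gadget. The sources for $g$ are the sources of $H$ in $g$, together with each $u\in g$, labelled $d(u)$, for which some edge $yu$ entering $g$ has $d(y)+w(yu)=d(u)$. We call such an edge \emph{tight}. With these sources, the function $d$ of the gadget is the restriction of that of $H$.

Each band has a \emph{clock}, which is defined once the band has \emph{started}. The top band starts with clock $0$. During the run, leaves \emph{fire} and other clusters are \emph{opened}. A cluster is \emph{active} if this has not yet happened to it, and it is the root of a started band or its parent has been opened. If the root of a band is opened at time $t^*$, the \emph{$\theta$-ticks} of that band are the times $t^*+i\theta$ for integers $i\ge0$.

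An \emph{alarm} at a core vertex $z$ is a number that is at least $d(z)$. The \emph{key} of a cluster is the least alarm raised so far at any of its vertices. Active clusters are disjoint intervals in a fixed order of the core, so we maintain them and their keys with Fact~\ref{fact:tools}(c).

An active non-root cluster $Z$ of scale $\theta$ is \emph{examined} when it becomes active, when its key drops, and at each $\theta$-tick. If $\key(Z)$ is at most the clock of its band plus $2\theta$, then $Z$ is opened or, if it is a leaf, marked \emph{due}. To open any cluster $Z$ of scale $\theta$, we raise the alarm $\key(Z)+24\theta$ at one vertex of each child and make the children active.

\subparagraph{$\textsc{Offer}(v,\kappa)$.}
Raise the alarm $\kappa+h(v)$ at $c(v)$. If $v$ lies in a gadget, pass the offer to it.

\subparagraph{$\textsc{Advance}(B,t)$.}
Do nothing if $\clock(B)\ge t$. Otherwise move the clock forward to $t$, with the following stops. While the root is active, the clock stops when it reaches the key of the root, and the root is opened (or fires, if $B$ is trivial). After that, the clock stops at each tick at which a cluster is to be examined or a timer is to run. Before the clock moves, all work for the current tick is done and all due leaves fire.

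\subparagraph{Firing.}
For a cross edge $xy$ of $B$ with span $\ell$, the call $\textsc{Probe}(x,y)$ makes $\textsc{Query}(x,\clock(B),\ell/50)$. If this returns $d(x)$, it raises the alarm $d(x)+w(xy)+h(y)$ at $c(y)$. A leaf $X$ of $B$ fires at time $T=\clock(B)$ as follows.
\begin{enumerate}[(F1)]
\item Unless $B$ is trivial, start the band of $X$ with clock $T$. For each gadget $g$ with $B(g)=B$ and each light edge whose port $y$ has $c(y)\in X$, append the edge to the \emph{queue} of $g$ with timestamp $T$.
\item For each cross edge $xy$ of $B$ with $c(x)\in X$, call $\textsc{Probe}(x,y)$ and $\textsc{Probe}(y,x)$.
\item For each such edge, let $Y$ be the leaf of $B$ containing $c(y)$. If $Y$ has not fired, raise the alarm $T+2\ell$ at $c(y)$, and let $\theta$ be the scale of the active cluster that now contains $c(y)$. If this cluster is not due and $\theta>\ell/1000$, set a \emph{timer}. It calls $\textsc{Probe}(x,y)$ at each $(\theta/16)$-tick until $Y$ fires.
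\end{enumerate}

\subparagraph{$\textsc{Settle}(z,t)$, for a core vertex $z$.}
While $z$ lies in an active cluster whose band $B$ has $\clock(B)<t$, call $\textsc{Advance}(B,t)$. If the trivial band of $z$ has fired at a time less than $t$, return that time. Otherwise return ``later''.

\subparagraph{$\textsc{Query}(x,t,\tau)$.}
If $x$ is in the core, return $\textsc{Settle}(x,t)$. Otherwise let $g$ be its gadget, and write $a=a(g)$ and $\Delta=\Delta(g)$.
\begin{enumerate}[(G1)]
\item Call $\textsc{Settle}(z_g,t)$. If the answer is ``later'' and $\tau\ge\Delta$, return ``later''. Let $t_0$ be $t$ if the answer is ``later'', and the returned value otherwise.
\item If $B(g)$ has started, call $\textsc{Advance}(B(g),t)$.
\item If this step has not yet been done for $g$, then for each heavy edge $vu$ with $u\in g$ and weight $w$, call $\textsc{Query}(v,t_0-w/2,w/10)$. If it returns $d(v)$, offer $d(v)+w$ at $u$ to $g$.
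\item While the first edge $yu$ in the queue of $g$ has timestamp $T\le t-a/2$, call $\textsc{Query}(y,T+a/4,a/8)$, offer $d(y)+w(yu)$ at $u$ to $g$, and then remove the edge.
\item Return the answer of the structure of $g$ to $\textsc{Query}(x,t,\tau)$.
\end{enumerate}

\subsection{Correctness}

The procedures call one another, but the time argument never increases along a chain of nested calls. Moreover, a call made by a band uses that band's clock as its time. This has three consequences.
\begin{itemize}
\item Promise (Q1) holds for every internal call on $H$.
\item A band that is being advanced is never advanced by a nested call.
\item The clock of the band of a leaf $X$ does not move until the firing of $X$ is complete.
\end{itemize}

\begin{lemma}\label{lem:correct}
The following hold throughout a run.
\begin{enumerate}[(A)]
\item If $z$ lies in an unfired leaf of a started band $B$, then $d(z)\ge\clock(B)$.
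\item All alarms and offers are valid upper bounds, all queries keep their promises, and all answers are correct.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction over the execution, and over the recursion for the structures of the gadgets.

\emph{Basic bounds.} If a leaf of scale $\theta$ fires at time $T$, its key is at most $T+2\theta$. With (A), its vertices $z$ satisfy
\begin{equation}\label{eq:leaf}
T\le d(z)\le T+26\theta .
\end{equation}
In particular a trivial band fires exactly at time $d(z)$. So $\textsc{Settle}(z,t)$ returns $d(z)$ if $d(z)<t$, and ``later'' otherwise.

Let $Z$ be an active non-root cluster of scale $\theta$ in $B$. Its parent was opened with key at most the clock plus $4\theta$, and has diameter at most $48\theta$. Hence
\begin{equation}\label{eq:active}
d(z)\le\clock(B)+52\theta\quad\text{for all }z\in Z .
\end{equation}
If $Z$ is not due, it was examined within the last $\theta$ time units, so $\key(Z)>\clock(B)+\theta$. Thus in (F3) a timer has $\theta<2\ell$, and its period is less than $\ell/8$.

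By \eqref{eq:span} and \eqref{eq:leaf}, in (F2) the vertices $x$, $y$ and $c(y)$ all have $d$-value at most $T+2\ell$. So the alarm in (F3) is valid, and all probes satisfy (Q2). The other alarms are valid by the triangle inequality.

\emph{Proof of (A).} When a band starts, (A) is inherited from its parent. Suppose that the clock of $B$ is about to move to $t'$. No leaf of $B$ is due, and every active cluster of $B$ has key at least $t'$. Let $z$ minimize $d$ over the unfired leaves of $B$, and assume for contradiction that $d(z)<t'$.

Take a shortest path from a source to $z$. Let $y$ be its first vertex for which $c(y)$ lies in an unfired leaf of $B$. Then $d(y)+h(y)\le d(z)<t'$, so the alarm $d(y)+h(y)$ has not been raised at $c(y)$. By (Q1), $y$ is not the first vertex of the path. Let $x$ be its predecessor. Then $xy$ is a cross edge, and every call $\textsc{Probe}(x,y)$ so far received the answer ``later''. The cases below show that there was such a call. If the last one was at time $t_f$, then by \eqref{eq:span},
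\[
d(z)\ge d(x)+w(xy)+h(y)\ge t_f-\ell/50+\ell/2>t_f+\ell/8 .
\]
We derive the opposite inequality in each case, using $d(z)\le d(c(y))$.
\begin{itemize}
\item If $c(x)$ lies outside $B$, then $xy$ belongs to a proper ancestor of $B$. The leaf of that ancestor containing $c(y)$ fired at some time $T$, and (F2) called $\textsc{Probe}(x,y)$. By \eqref{eq:span} and \eqref{eq:leaf}, $d(c(y))\le T+\ell/8\le t_f+\ell/8$.
\item Otherwise $c(x)$ lies in a leaf of $B$ that fired at some time $T\le t_f$. Suppose (F3) set no timer. The leaf containing $c(y)$ was not due, since it would have fired by now. So $\theta\le\ell/1000$, and \eqref{eq:active} gives $d(c(y))\le T+\ell/8$.
\item If (F3) did set a timer, then it is still running, and $d(z)<t'\le t_f+\ell/8$.
\end{itemize}

\emph{Proof of (B) for a gadget query.} An answer in (G1) is correct, because $d(x)\ge d(z_g)-\Delta\ge t-\tau$. If we pass (G1), then $d(z_g)<t$ or $\tau<\Delta$, and $t_0=\min\{t,d(z_g)\}$. With (Q2) and (II), this gives
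\begin{equation}\label{eq:life}
t_0-\Delta\le d(u)\le t_0+101\Delta\quad\text{for all }u\in g .
\end{equation}

In (G3) we have $w\ge1000\Delta$ and $d(v)\le t_0+101\Delta+w$, so (Q2) holds. If the edge $vu$ is tight, then $d(v)\le t_0+101\Delta-w<t_0-w/2-w/10$, so the query returns $d(v)$. Hence (G3) offers all sources that arise from heavy edges.

A query on a vertex of $g$ that is nested in (G3) has time at most $t_0-500\Delta$, which is less than $d(z_g)$. By \eqref{eq:life} and (Q2), its tolerance $\tau$ exceeds $\Delta$. So it returns in (G1), and (G3) is not re-entered.

Now let $y$ be a port. If $B(g)$ is trivial, the leaf containing $c(y)$ has scale $0$. Otherwise $c(y')$ lies in a different leaf for some port $y'$, and (III) bounds the scale $\theta$ by $1024\theta<a/100$. If this leaf fires at time $T$, then \eqref{eq:leaf} and $h(y)\le a/1000$ give
\[
T-a/1000\le d(y)\le T+a/500 .
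\]
So the query in (G4) satisfies (Q2) and returns $d(y)$. Calls nested in it have time at most $T+a/4$, so they do not process the same queue entry or a later one.

Consider a light edge $yu$ that has not been processed when we reach (G5). One possibility is that its timestamp exceeds $t-a/2$. The other is that its leaf has not fired. In that case $d(c(y))\ge t$ by (A), applied to $B(g)$ after (G2), or to an ancestor after (G1) if $B(g)$ has not started. Either way, $d(y)+w(yu)\ge t-a/2-a/1000+a\ge t$.

So every source of $g$ with label less than $t$ has been offered to $g$. The query in (G5) therefore satisfies (Q1). It inherits (Q2), and its answer is correct.
\end{proof}

\subsection{Running time}

\begin{lemma}\label{lem:run}
A run of $q$ operations on $H$ takes $O((N+q)\log^*N)$ time outside the gadgets. It passes at most $q+O(N)$ operations to the gadgets in total.
\end{lemma}
\begin{proof}
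A non-root cluster of scale $\theta$ becomes active with key at most the clock plus $52\theta$. So it is examined at $O(1)$ ticks. A timer has period greater than $\ell/16000$ and, by (A), ends within time $2\ell$. So it runs $O(1)$ times. Each leaf fires once, and each edge leaving a gadget is handled once for that gadget in (G3) or (G4). Hence there are $O(N)$ internal queries and offers, and $O(N+q)$ alarms. Each offer or query passes at most one operation to a gadget, apart from the $O(N)$ offers in (G3) and (G4).

In $\textsc{Settle}$, each call of $\textsc{Advance}$ except the last fires a leaf containing $z$, and is charged to that leaf.

It remains to find the ticks. A band keeps one list of waiting clusters and timers per scale. It also keeps a stack with the latest tick of each scale, from the scale of the root down to the finest non-empty list. The next stop is the next tick of that list. The stack is updated like a binary counter, so it costs $O(1)$ amortized time per stop and per push. A new cluster or timer is at most four scales below a cluster that was just active, so it causes $O(1)$ pushes of one comparison each. Every stop examines a cluster or a timer. Fact~\ref{fact:tools}(c) now gives the bound.
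\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
By (I), the recursion has depth $D=O(\log^*N)$, and the graphs at any one depth are disjoint subgraphs of $H$. By Lemma~\ref{lem:run}, those at depth $j$ receive $q+O(jN)$ operations in a run. Summing over $j$, a run takes $O((q+DN)D^2)$ time.

At one depth, the decompositions, bands and cross edges cost $O(ND^2)$ time. Computing $h$ takes one run on each gadget, with $O(N)$ operations in total, and so costs $O(ND^3)$. Over all depths, preprocessing takes $O(ND^4)$ time.
\end{proof}

\section{Decomposing an arbitrary graph}\label{sec:decomp}

We now prove Proposition~\ref{prop:decomp}. Let $k_1$ be the least power of two that is at least $\log N$, and $k_{i+1}$ the least power of two that is at least $\log k_i$. Let $L$ be the last index with $k_L\ge128$, and put $W_i=k_i^3$. Then $L=O(\log^*N)$ and $k_L=O(1)$. Also $2^{k_i/2}\ge8000k_i$, and $W_{i+1}\le k_i/4$ for $i<L$. The large powers of two used below are obtained by repeated squaring.

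We use one simple search. Suppose $q$ numbers lie in a range that is cut into $R$ slots of equal ratio, where $R$ is a power of two. Repeatedly keep the half of the range that contains fewer numbers, and stop early if none remain. This finds a slot containing at most $q/R$ numbers in $O(q+1)$ time.

\subsection{One round}

Round $i$ turns a graph $H_{i-1}$ into $H_i$, starting from $H_0=H$. The vertices of these graphs are called \emph{nodes}, and are disjoint sets of vertices of $H$. Their edges are edges of $H$, whose tails may have been \emph{moved}. Every edge remains a lightest edge at its head. Write $k=k_i$ and $W=W_i$, and let $\lambda(v)$ be the least weight at a node $v$.

\subparagraph{Step 1: seeds.}
Compute an MST of $H_{i-1}$. Choose a non-empty set $S$ of \emph{seeds}, containing the earlier seeds, such that every component of the MST minus $S$ has fewer than $k$ nodes. The usual bottom-up greedy choice adds at most $N/k+1$ nodes, so $|S|=O(N/k)$. Two passes over the MST give
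\[
\rho(v)=\max\{\lambda(v),\beta(v,S)\},
\]
which is the weight of a known edge. An edge of weight $w$ with head $v$ and tail $u$ satisfies
\begin{equation}\label{eq:rho}
\rho(u)\le\rho(v),\qquad w\le\rho(v),\qquad\text{and}\quad w=\rho(v)\ \text{ if }\ \rho(u)<\rho(v).
\end{equation}
Indeed, $\rho(v)=\max\{w,\beta(v,S)\}$, which is at least $\lambda(u)$ and $\beta(u,S)$. If $\beta(v,S)>w$, then $\beta(u,S)=\beta(v,S)$.

\subparagraph{Step 2: cells.}
An edge is a \emph{link} if the $\rho$-values of its ends differ by a factor of at most $2^{3W}$. In each component of links, cut the positive reals into consecutive periods of ratio $2^W$. Walking along a spanning tree of links finds the period of each $\rho(v)$ in $O(1)$ time per node.

Cut each period into $k^2/2$ slots of ratio $2^{2k}$. Use the search above to find a slot position that, over all periods, contains at most a $2/k^2$ fraction of the component's nodes. These nodes are \emph{bad}. The geometric midpoints of the chosen slots cut the reals into \emph{windows} of ratio $2^W$. A \emph{cell} is a component of the links whose two ends lie in the same window.

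Let $g$ be a cell without bad nodes, and let $a$ and $b$ be its least and greatest $\rho$-values. An edge leaving $g$ either changes window or is not a link. By \eqref{eq:rho}, it is therefore of one of two kinds.
\begin{itemize}
\item A \emph{lower edge} has its head in $g$ and weight in $[a,b]$. Its tail $v$, a \emph{lower neighbour}, has $\rho(v)\le2^{-k}a$.
\item An \emph{upper edge} has its tail in $g$. Its weight equals the $\rho$-value of its head, and is at least $2^kb$.
\end{itemize}
If $g$ has no seed, then it has a lower neighbour, because $\rho$ does not exceed $b$ along a bottleneck path from $g$ to $S$.

\subparagraph{Step 3: peeling.}
A cell is \emph{kept} if it has a seed, a bad node, or at least $k$ nodes. Its \emph{anchor} is an edge of weight $\rho(v)$, for one of its nodes $v$.

For any other cell, use Fact~\ref{fact:tools}(b) to find the heaviest MST edge $f$ on the paths between its lower neighbours, if there is more than one. Note that $w(f)\le b$. If $w(f)>2^{-k/2}a$, the cell is kept, with anchor $f$.

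All remaining cells are \emph{peeled}. The vertices of a peeled cell $g$ form a gadget, with $a(g)=a$ and $\Delta(g)=4kb$. We remove these cells in an order in which each comes after the cells of its lower neighbours. To remove $g$, move the tails of its upper edges to the current tail of one of its lower edges. Then delete $g$ and its lower edges.

\subparagraph{Step 4: contraction.}
An \emph{atom} is a component of the MST edges that are lighter than the $\rho$-value of their head. Its nodes share one value $\rho$ and none is a seed. So it lies in one cell and has fewer than $k$ nodes.

For each atom in a kept cell, consider the $k$ slots of ratio $2^k$ just below $\rho$. Use the search above to find a slot $(\mu,2^k\mu]$ that contains no edge of the atom. Contract the edges of the atom that have weight at most $\mu$, and delete loops. Every edge leaving a contracted set has weight at least $2^k\mu$. The resulting graph is $H_i$.

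\begin{lemma}\label{lem:round}
A round takes $O(N\log^*N)$ time and has the following properties.
\begin{enumerate}[(a)]
\item Every edge of $H_i$ is a lightest edge at its head. Bottleneck distances between nodes are the same as in $H$.
\item The value $\rho$ of the node containing a given vertex never increases from one round to the next.
\item Every node $v$ induces a connected subgraph of $H$ of diameter at most $\lambda(v)/4000$. Every peeled cell induces a connected subgraph of diameter at most $2kb$.
\item There are $O(N/k)$ distinct anchors. The weight of each edge of $H_i$ is within a factor $2^{2W}$ of the anchor of its head's cell.
\end{enumerate}
\end{lemma}
\begin{proof}
The time bound follows from Fact~\ref{fact:tools}.

(a) When a cell $g$ is removed, the tails of its lower edges are joined to one another by paths of edges lighter than $a$. These paths avoid $g$. Inside $g$, all nodes are joined by edges of weight at most $b$, and upper edges are heavier than $b$. So the removal changes no bottleneck distance between other nodes. Neither does Step~4, which contracts only edges lighter than all edges that leave the contracted set.

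A moved edge is heavier than the $\rho$-value of its new tail, so it is not lighter than any edge headed there. An edge leaving a contracted set is not a lightest edge at any node of the set, so its head lies outside.

(b) Seeds are never peeled or contracted, and they keep their lightest edges. For any other node, $\rho$ equals the bottleneck distance to the seeds. This distance is preserved by (a), and the set of seeds grows.

(c) An edge of weight $w$ moved in round $i$ has $\rho=w$ at its head and $\rho\le2^{-k_i}w$ at its new tail. By (b) this remains true, so the edge never lies inside an atom or a cell. Hence nodes and cells are connected in $H$. By induction, a contracted set has diameter at most $2k\mu$, while its leaving edges have weight at least $2^k\mu$. A peeled cell has fewer than $k$ nodes, each of diameter less than $b$, joined by edges of weight at most $b$.

(d) There are $O(N/k)$ cells with a seed, a bad node, or at least $k$ nodes. Any other anchor $f$ is the heaviest MST edge between two lower neighbours, each of which is joined to $S$ by edges lighter than $f$. So in Kruskal's algorithm, $f$ merges two components that both contain seeds. Fewer than $|S|$ edges do this.

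In a kept cell, every $\rho$-value is within a factor $2^{W+k}$ of the anchor. An edge that is lighter than the $\rho$-value of its head has both ends in one atom. If it survives Step~4, its weight is at least $2^{-k^2}\rho$. Finally, $W+k+k^2\le2W$.
\end{proof}

\subsection{The gadgets}

After round $L$, each node of $H_L$ that is a single vertex becomes a core vertex. Each larger node $v$ becomes a gadget $g$. We attach a new core vertex to it by an edge of weight $a(g)=\lambda(v)/4000$, and set $\Delta(g)=2a(g)$. This new edge is the only light edge of $g$.

For a peeled gadget, a leaving edge of $H$ is light if its head is in the gadget, and heavy otherwise.

\begin{lemma}\label{lem:sep}
Let $g$ be peeled in round $i$, and let $g'$ be another gadget.
\begin{enumerate}[(a)]
\item If $g'$ is peeled in round $i$ and contains a lower neighbour of $g$, then $1000\Delta(g')\le a(g)$.
\item The same holds if $g'$ is formed after round $i$ and contains a node that had $\rho\le2^{-k_i}a(g)$ in round $i$.
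\item If $g'$ is peeled after round $i$ and contains the head of an upper edge of $g$, then $1000\Delta(g)\le a(g')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b'$ be the greatest $\rho$-value of $g'$ in the round in which it is peeled.

(a) If the connecting edge is a link, the two cells lie in different windows and have no bad nodes, so $b'\le2^{-2k_i}a(g)$. Otherwise $b'\le2^{W_i-3W_i+W_i}a(g)$.

(b) If $g'$ is peeled in round $j>i$, then Lemma~\ref{lem:round}(b) gives $b'\le2^{W_j-k_i}a(g)\le2^{-k_i/2}a(g)$. If $g'$ is a node of $H_L$, its value $\lambda$ is at most $2^{-k_i}a(g)$.

(c) The head has $\rho\ge\lambda\ge2^{k_i}b$ in every later round $j$, where $b$ belongs to $g$. So $a(g')\ge2^{k_i-W_j}b\ge2^{k_i/2}b$.

In each case the claim follows from $2^{k_i/2}\ge8000k_i$.
\end{proof}

We also need to bound how far tails move. Suppose an edge of weight $w$ has its original tail in a peeled gadget $g'$. We claim that all its moves together displace the tail by at most $2\Delta(g')\le w/500$.

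Use induction over the moves. A move out of a cell crosses that cell and one of its lower edges, whose ends are within distance $2b$. So it displaces the tail by at most the cell's value $\Delta$. By Lemma~\ref{lem:sep}(b), these values fall by a factor of at least $1000$ from each move to the next. This proves the claim.

\begin{lemma}
The decomposition satisfies criteria (I)--(III).
\end{lemma}
\begin{proof}
A gadget is connected by Lemma~\ref{lem:round}(c). It has at most $k_1k_2\cdots k_L\le k_1^2\le4\log^2N$ vertices. This is (I).

Let $g$ be a peeled gadget. A light edge of $g$ is a lower edge in the round in which $g$ is peeled, so its weight lies in $[a,b]$. Suppose its port lies in a gadget $g'$. Then $1000\Delta(g')\le a(g)$ by part (c), (a) or (b) of Lemma~\ref{lem:sep}, according as $g'$ was formed before, in, or after that round.

A heavy edge of $g$ is either an upper edge in that round, or it was deleted in an earlier round as a lower edge of some cell $g_0$. In the first case its weight is at least $2^kb\ge1000\Delta(g)$. In the second case its weight is at least $a(g_0)\ge1000\Delta(g)$, by Lemma~\ref{lem:sep}(b).

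By induction on $a(g)$, each port $y$ has $h(y)\le a(g)/1000$. So $g\cup\{c(y)\}$ has diameter at most $2kb+2b\le\Delta(g)$. This is (II).

For (III), each $c(y)$ is within distance $3a(g)/1000$ of a lower neighbour of $g$, by the bound on moved tails. Lower neighbours have diameter at most $2^{-k}a(g)$. Since $g$ was peeled, their bottleneck distances are at most $2^{-k/2}a(g)$.

Finally, let $g$ come from a node $v$ of $H_L$. Every edge of $H$ leaving it has weight at least $\lambda(v)=2000\Delta(g)$. For an edge that is still in $H_L$ this is the definition of $\lambda(v)$, and for a deleted edge it follows from Lemma~\ref{lem:round}(b). The diameter bound in (II) is Lemma~\ref{lem:round}(c). Criterion (III) is immediate, as there is only one port.
\end{proof}

\subsection{Sorting the core}

Let $\mathcal T$ be an MST of $H_L$, with each node represented by its core vertex. By Lemma~\ref{lem:round}(a), it has the same bottleneck distances as $H$. By the bound on moved tails and Lemma~\ref{lem:round}(c), the ends of an edge of weight $w$ are within distance $2w$.

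\begin{lemma}
The rounded weights of criterion (IV) can be computed and sorted in $O(N\log^*N)$ time.
\end{lemma}
\begin{proof}
Sort the $O(N/\log N)$ anchors of round~1. Cut the list into groups wherever the ratio of consecutive weights exceeds $2^N$. Take the first weight of each group as its \emph{base}. To \emph{locate} an edge is to assign it a group, and to find the least number $\hat w\ge w$ of the form base times $2^j$, together with $j$. Each anchor of round~1 is located from its predecessor by a binary search over $O(N)$ exponents, in $O(\log N)$ time.

An anchor of round $i+1$ is an edge of $H_i$. By Lemma~\ref{lem:round}(d), it is within a factor $2^{2W_i}$ of a known anchor of round $i$. A binary search locates it, in the same group, in $O(\log k_i)=O(k_{i+1})$ time. There are $O(N/k_{i+1})$ such anchors, so each round costs $O(N)$. Since $W_L=O(1)$, every edge of $\mathcal T$ is then located in constant time.

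Each located edge is within a factor $2^{N/8}$ of a round-1 anchor of its group. So rounded weights in different groups have ratio at least $2^{N/2}$. Within a group the ratios are powers of two. The exponents are integers of size $O(N^2)$, so radix sort orders the edges by group and exponent in linear time.
\end{proof}

There are $O(\log^*N)$ rounds, each taking $O(N\log^*N)$ time. This proves Proposition~\ref{prop:decomp}, and with it Theorems~\ref{thm:online} and~\ref{thm:sssp}.

\end{document}
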